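\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\E}{\mathcal E}
\newcommand{\Eb}{\overline{\mathcal E}}
\newcommand{\AS}{\mathcal{AS}}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
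\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Exact differentials and Witten's class]{Exact differentials in characteristic $p$\\ and Witten's $p$-spin class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The pointed curves in characteristic $p$ that carry an exact differential with prescribed orders modulo $p$ form a smooth moduli space. We determine its cohomology class on $\Mb_{g,n}$ for every genus and every choice of orders: up to a power of $p$, it is Witten's $p$-spin class. This represents Witten's virtual class, for prime $r$, by an actual fundamental class. As applications, we find all Tango numbers of curves of genus $g$, we solve the deformation problem for Artin-Schreier covers by a numerical criterion, and we decide in all remaining cases whether their moduli space is connected.
\end{abstract}

\maketitle

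\section{Introduction}

Let $X$ be a smooth projective curve of genus $g$ over an algebraically closed field $k$ of characteristic $p>2$. A rational differential on $X$ is exact precisely when the Cartier operator $V$ kills it. The divisor of a non-zero exact differential can be written as
\begin{equation}\label{eqdiv}
\dv(df)=pZ+\sum_{i=1}^n a_iP_i,\qquad 0\le a_i\le p-2,
\end{equation}
with distinct points $P_i$. Multiplying $df$ by a $p$-th power changes only $Z$. The largest value of $\deg Z$ as $f$ varies is the \emph{Tango number} of $X$. It governs the injectivity of Frobenius on the cohomology of negative line bundles \cite{Tango}, and curves for which it equals $(2g-2)/p$ underlie Raynaud's counterexamples to Kodaira vanishing \cite{Raynaud}.

Which curves, and how many, carry an exact differential of a given shape? Wakabayashi \cite{Wak} raises this question and introduces the relevant moduli spaces. For $\ba=(a_1,\dots,a_n)$, let $\E_g(\ba)$ classify smooth pointed curves $(X;P_1,\dots,P_n)$ with a differential as in \eqref{eqdiv}, taken up to multiplication by $p$-th powers. It is empty unless
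\begin{equation}\label{eqD}
D=D_g(\ba):=\frac{(p-2)(g-1)+a_1+\dots+a_n}{p}
\end{equation}
is an integer. It extends over the stable curves to a stack $\varphi:\Eb_g(\ba)\to\Mb_{g,n}$.

\begin{theorem}[Wakabayashi, 2020]\label{thmWak}
The stack $\Eb_g(\ba)$ is smooth and proper, the map $\varphi$ is finite, and $\E_g(\ba)$ is empty or of pure dimension $3g-3+n-D$.
\end{theorem}

This leaves open the class of $\Eb_g(\ba)$, and with it the enumerative geometry of exact differentials. The answer turns out to come from characteristic zero. For each $r\ge2$, Witten \cite{Witten} proposed classes $W^r_{g,n}(\ba)\in H^*(\Mb_{g,n},\Q)$, whose intersection numbers with $\psi$-classes are governed by the $r$-th Gelfand-Dickey hierarchy \cite{FSZ}. In positive genus they are constructed as virtual classes on spaces of $r$-th roots of the canonical bundle \cite{PV,Chiodo,FJR}. When $r=p$, the complex degree of $W^r_{g,n}(\ba)$ is the number \eqref{eqD}. We fix a prime $\ell\ne p$ and identify the $\ell$-adic cohomology of $\Mb_{g,n}$ over $k$ with that over $\C$.

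\begin{theorem}[Theorem~\ref{thmmain}]\label{thmmainintro}
For all $g$, $n$ with $2g-2+n>0$ and all $\ba\in\{0,\dots,p-2\}^n$ for which $D$ is an integer,
$$\varphi_*[\Eb_g(\ba)]=p^{D}\,W^p_{g,n}(\ba)\quad\text{in }H^{2D}(\Mb_{g,n},\Q_\ell).$$
\end{theorem}

Pandharipande, Pixton and Zvonkine \cite{PPZ15,PPZ19} give explicit tautological formulas for the right-hand side, so the class of every $\Eb_g(\ba)$ is now explicit. Read in the other direction, the theorem constructs Witten's class, for prime $r$, as a positive multiple of the push-forward of the fundamental class of a smooth proper stack.

Our first application determines which Tango numbers occur. For $m=(2g-2)/p$, existence is due to Hoshi \cite{Hoshi} and the dimension to Wakabayashi.

\begin{theorem}[Theorem~\ref{thmtango}]
Let $g\ge2$. The smallest Tango number in genus $g$ is $\lfloor (g-1)/(p-1)\rfloor$, and a general curve attains it. For every integer $m$ with $(g-1)/(p-1)\le m\le(2g-2)/p$, the curves with Tango number $m$ form a non-empty subset of $\M_g$ of dimension $4g-4-(p-1)m$.
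\end{theorem}

The second application concerns the moduli space $\AS_g$ of $\Z/p\Z$-covers of $\PP^1$ of genus $g=d(p-1)/2\ge2$. Call an integer $e\geq2$ a \emph{conductor} if $e\not\equiv1\bmod p$, and let $\bar e\in\{2,\dots,p\}$ be its residue. The conductors at the branch points of a cover form a partition $E$ of $d+2$, and the covers with given $E$ form an irreducible stratum $\Gamma_E$ \cite{PZ}. Pries and Zhu began the study of the closure relations among these strata, and Dang \cite[\S2.3]{DangHT} poses their determination as the deformation problem for Artin-Schreier covers. An \emph{elementary splitting} replaces one part $e$ of $E$ by conductors $e_1,\dots,e_s$ with sum $e$, where $s\ge2$ and
\begin{equation}\label{eqelem}
p+s\le \bar e_1+\dots+\bar e_s\le 2p,\qquad \bar e_i\le p+2-s\ \text{ for all } i.
\end{equation}

\begin{theorem}[Theorem~\ref{thmAS}]
The stratum $\Gamma_E$ lies in the closure of $\Gamma_{E'}$ if and only if $E'$ is obtained from $E$ by a sequence of elementary splittings.
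\end{theorem}

\begin{corollary}[Corollary~\ref{corconn}]
For $p\ge5$, the space $\AS_g$ is connected if and only if $g=(p-1)/2$ or $g>(p-1)(p-2)$.
\end{corollary}

Dang \cite{DangConn,DangHT} settled $p\le5$, proved disconnectedness in the stated range, and proved connectedness for $g\ge(p^3-2p^2+p-8)(p-1)/8$. The genera in between are listed as open in \cite{DangHT}.

We do not prove Theorem~\ref{thmmainintro} in the Chow ring, and we have no analogue for composite $r$.

\subsection{Structure of this paper}

In Section~\ref{sec2}, the Cartier operator is viewed as a map of sheaves on a stable curve, and exactness becomes a polynomial equation for a connection. We solve this equation locally. In Section~\ref{sec3}, the local solutions are used to describe $\Eb_g(\ba)$ and its boundary. Section~\ref{sec4} proves Theorem~\ref{thmmainintro}. Sections~\ref{sec5} and~\ref{sec6} contain the two applications, and Section~\ref{sec7} gives examples.

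\subsection{Comparison with earlier work}

The connections of Section~\ref{sec2} are Wakabayashi's pre-Tango structures, which he identifies with dormant Miura opers. We reprove Theorem~\ref{thmWak} because we need the scheme structure at the boundary in a precise form. Related spaces of exact forms are studied by Hippold \cite{Hippold}.

The comparison rests on the characterization of Witten's class in \cite{PPZ15}, which uses Teleman's classification \cite{Teleman}. In characteristic zero, Buryak, Rossi and Zvonkine \cite{BRZ} showed that residueless differentials give a partial cohomological field theory, and the appendix to \cite{PPZ19} conjectures a relation between Witten's class at $r=0$ and strata of holomorphic differentials. We know of no earlier link between Witten's class and the Cartier operator.

That exact forms control deformations of Artin-Schreier covers is due to Dang \cite{DangHT}. His criterion asks for a Hurwitz tree, whose existence is tested case by case by solving polynomial equations. Theorem~\ref{thmmainintro} removes that step. Lemmas~\ref{lemconstruct} and~\ref{lemdegen} give a direct proof of the version of his criterion that we use.

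\section{Connections and the Cartier operator}\label{sec2}

Let $(C;P_1,\dots,P_n)$ be a stable pointed curve over a $k$-scheme $S$. Write $\omega$ for its relative dualizing sheaf and $\Omega=\omega(P_1+\dots+P_n)$. The open set $C^\circ$ of smooth unmarked points is schematically dense, so identities can be checked there.

A local generator $\theta$ of $\Omega$ determines a derivation $\partial$ by $du=(\partial u)\theta$, and $\partial^p=c\partial$ for a unique regular function $c$. Indeed, $c=0$ for $\theta=dx$ and $c=1$ for $\theta=dx/x$, and the general case follows from Hochschild's formula for $(v\partial)^p$. Define
$$\cC:\Omega\to\Omega^{\otimes p},\qquad \cC(u\theta)=(cu-\partial^{p-1}u)\,\theta^p.$$
By Jacobson's formula
\begin{equation}\label{eqjac}
(\partial+u)^p=\partial^p+u^p+\partial^{p-1}(u),
\end{equation}
the section $\alpha^p-\cC(\alpha)$ is the $p$-curvature of $d+\alpha$. Hence $\cC$ does not depend on $\theta$. On a smooth curve over $k$ we have $\cC(\alpha)=V(\alpha)^p$.

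By a \emph{connection} we mean an $\cO_S$-linear connection $\nabla:\Omega\to\Omega\otimes\Omega$. Locally we write $\nabla\theta=-w\,\theta\otimes\theta$, so that $u\theta$ is horizontal if and only if $\partial u=wu$. The residue of $w\theta$ at $P_i$ is independent of $\theta$, and we call it the \emph{exponent} of $\nabla$ at $P_i$. We say that $\nabla$ has \emph{type} $\ba$ if this exponent is $a_i+1$ for each $i$. For a section $\alpha$ of $\omega$, we write $\nabla+\alpha$ for the connection with $w\theta$ replaced by $w\theta+\alpha$. The sheaf of connections of type $\ba$ is a torsor under $\omega$.

\begin{lemma}\label{lemh}
The expression
$$h(\nabla):=\big((\partial+w)^{p-1}(1)-c\big)\,\theta^{p-1}$$
defines a global section of $\Omega^{\otimes(p-1)}$. If $\eta$ is horizontal, then $\cC(\eta)=-h(\nabla)\eta$.
\end{lemma}

\begin{proof}
In the frame $\theta$, the operator $\nabla_\partial$ is $N=\partial-w$. We have
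$$(N+w)\circ vN^j=(\partial v+wv)N^j+vN^{j+1}$$
for any function $v$. Expanding $\partial^{p-1}=(N+w)^{p-1}$ therefore gives $\cC=\sum_{j=0}^{p-1}v_j\nabla_\partial^j$ with $\cO_C$-linear maps $v_j$ and $v_0=-h(\nabla)$. This expansion is unique, because $1,\partial,\dots,\partial^{p-1}$ are linearly independent over $\cO_C$ on $C^\circ$. If $\partial'$ is a unit multiple of $\partial$ and $j\ge1$, then $\nabla_{\partial'}^j$ is a combination of $\nabla_\partial,\dots,\nabla_\partial^j$. So $v_0$ is independent of the frame, and both claims follow.
\end{proof}

\begin{definition}
A connection is \emph{exact} if $h(\nabla)=0$. We let $\Eb_g(\ba)$ be the stack of stable $n$-pointed curves of genus $g$ with an exact connection of type $\ba$, and $\E_g(\ba)$ its open substack of smooth curves.
\end{definition}

The next lemma shows that this agrees with the description in the introduction.

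\begin{lemma}\label{lemsmoothcurve}
Let $C$ be smooth over $k$. Taking horizontal sections gives a bijection between exact connections of type $\ba$ and non-zero exact rational differentials $\eta$ with $\dv\eta\equiv\sum a_iP_i\bmod p$, up to multiplication by $p$-th powers.
\end{lemma}

\begin{proof}
A non-zero rational differential $\eta=u\theta$ is horizontal for exactly one rational connection, given by $w\theta=du/u$. This connection determines $\eta$ up to a $p$-th power. Its residues show that it is regular of type $\ba$ if and only if $\dv\eta\equiv\sum a_iP_i$. By Lemma~\ref{lemh}, it is exact if and only if $\eta$ is.

It remains to see that an exact connection has a horizontal rational section. In a rational frame $dx$ we have $(\partial+w)^{p-1}(1)=0$. So $\partial+w$ kills some non-zero rational function $v$, and $v^{-1}dx$ is horizontal.
\end{proof}

We now solve the equation $h=0$ formally. Let $R$ be an Artin local $k$-algebra with residue field $k$. Let $A$ be $R[[x]]$ or $R[[x,y]]/(xy-\tau)$, with $\tau$ in the maximal ideal of $R$, and take $\theta=dx/x$. Put $z_m=x^m$ for $m\geq0$ and, in the second case, $z_{-m}=y^m$. Each element of $A$ is uniquely a series $\sum u_mz_m$ with $u_m\in R$, and $\partial z_m=mz_m$. This covers unmarked smooth points too, since a connection on $\omega$ near such a point $P$ is the same as a connection on $\omega(P)$ with exponent $1$.

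\begin{lemma}\label{lemnormal}
An element $w\in A$ defines an exact connection if and only if
$$w=\rho+\partial u/u,$$
where $\rho\in\F_p^\times$ and $u$ is a unit with $u_m=0$ for all $m\equiv-\rho\bmod p$.
\end{lemma}

\begin{proof}
Put $T=\partial+w$. Exactness means $T^{p-1}(1)=1$. By \eqref{eqjac}, $T^p-T$ is multiplication by a function, and if $w$ is exact, then evaluating at $1$ shows that this function is zero. So $A$ is the direct sum of eigenspaces of $T$, with eigenvalues in $\F_p$. Since $A$ is local, one of the components of $1$ is a unit $v$, say with eigenvalue $\rho$. Then $w=\rho+\partial u/u$ with $u=v^{-1}$.

For any $w$ of this shape, $T=u^{-1}\circ(\partial+\rho)\circ u$. Exactness thus becomes $(\partial+\rho)^{p-1}u=u$, which is the stated condition on the $u_m$. It forces $\rho\ne0$, because $u_0$ is a unit.
\end{proof}

\begin{corollary}\label{corlocal}
\begin{enumerate}[(i)]
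\item Let $R'\to R$ be a surjection of Artin local $k$-algebras, and in the nodal case let $\tau'$ be any lift of $\tau$. Every exact connection over $R$ lifts to an exact connection over $R'$. In the smooth case the lift has the same exponent.
\item Let $A=k[[x]]$ and let $w=\rho+\partial u/u$ be as in Lemma~\ref{lemnormal}. Then $w+\eps\beta$ is exact over $k[\eps]$ if and only if $\beta=\partial f$ for some $f\in A$ such that $x^\rho uf\theta$ is an exact differential. In that case $\beta=\partial(\partial b+wb)$ for some $b\in A$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), lift the coefficients $u_m$, keeping the zero ones zero. For (ii), apply Lemma~\ref{lemnormal} over $k[\eps]$. The reduction of the resulting unit agrees with $u$ up to a $p$-th power, so we may write that unit as $u(1+\eps f)$. Then $\beta=\partial f$, and the condition is that $uf$ has no terms $x^m$ with $m\equiv-\rho$. This says that $x^\rho uf\theta$ is exact. It also lets us solve $uf=(\partial+\rho)(ub)$, which gives $f=\partial b+wb$.
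\end{proof}

\section{The moduli space and its boundary}\label{sec3}

\begin{proposition}\label{propfinite}
The map $\varphi:\Eb_g(\ba)\to\Mb_{g,n}$ is representable and finite. Its source is empty unless $D\in\Z$. For $g=0$ it is a closed immersion.
\end{proposition}

\begin{proof}
Let $q$ be the universal curve. The obstruction to the existence of a connection of type $\ba$ is a section of $R^1q_*\omega\cong\cO$, and hence a constant. On a smooth curve, the residue theorem shows that it is $\pm(2g-2-\sum a_i)$. This vanishes in $k$ exactly when $D\in\Z$. In that case the connections of type $\ba$ form an affine bundle $\mathcal A$ over $\Mb_{g,n}$, modelled on $q_*\omega$. For $g=0$ we get $\mathcal A=\Mb_{0,n}$.

Now $\Eb_g(\ba)$ is the zero scheme of $h:\mathcal A\to q_*\Omega^{\otimes(p-1)}$. On the fibres, $h$ is a polynomial map of degree at most $p-1$, and its part of degree $p-1$ is $\alpha\mapsto\alpha^{p-1}$. Stable curves are reduced, so this part has no non-trivial zero. The homogenized equations therefore have no solution on the hyperplane at infinity. Thus $\varphi$ is both affine and proper.
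\end{proof}

Fix a $k$-point $(C,\nabla)$ of $\Eb_g(\ba)$. Define $L:\omega\to\Omega^{\otimes(p-1)}$ by $h(\nabla+\eps\alpha)=\eps L(\alpha)$, and put $\cK=\ker L$. The operator $L$ is linear over $p$-th powers. After pushing forward by the Frobenius map $F$, it is therefore a map of coherent sheaves, and its kernel and image can be computed on completed stalks.

On the smooth locus, a section $b\partial$ of $\Omega^{-1}$ gives an infinitesimal automorphism $1+\eps b\partial$. It sends $\theta$ to $(1+\eps\,\partial b)\theta$ and $w\theta$ to $(w+\eps\,\partial(wb))\theta$. Hence it changes $\nabla$ by $\eps\mu(b\partial)$, where
$$\mu:\Omega^{-1}\to\cK,\qquad \mu(b\partial)=d(\partial b+wb).$$
The map $\mu$ is also linear over $p$-th powers, and it is surjective on the smooth locus by Corollary~\ref{corlocal}(ii).

\begin{proposition}\label{propsmooth}
The stack $\Eb_g(\ba)$ is smooth. At each of its points, the smoothing parameters of the nodes pull back to part of a regular system of parameters. In particular, $\E_g(\ba)$ is dense.
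\end{proposition}

\begin{proof}
Let $R'\to R$ be a small extension of Artin local $k$-algebras with kernel $k\eps$, and let $(C_R,\nabla_R)$ be a deformation of $(C,\nabla)$. Choose any lift $C'$ of the pointed curve $C_R$ to $R'$. Cover $C$ by two affine open sets $U_1$, $U_2$ with $U_1\subset C^\circ$.

On $U_j$, choose a lift $\nabla_j'$ of $\nabla_R$ of type $\ba$. Then $h(\nabla'_j)=\eps\gamma_j$, and
$$h(\nabla_j'+\eps\alpha)=\eps(\gamma_j+L(\alpha)).$$
By Corollary~\ref{corlocal}(i), $\gamma_j$ lies in the image of $L$ on every completed stalk. Since $U_j$ is affine, it lies in the image on $U_j$. So we may assume that $\nabla_1'$ and $\nabla_2'$ are exact.

Their difference on $U_1\cap U_2$ is $\eps$ times a section of $\cK$. This section equals $\mu(\xi)$ for some vector field $\xi$ on the affine set $U_1\cap U_2$. We reglue the two pieces of $C'$ by $1\pm\eps\xi$, with the sign that cancels the difference. This gives a lift of $(C_R,\nabla_R)$ and proves smoothness.

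The regluing does not change $C'$ near the nodes. Taking $R'=k[\eps]$, we see that the tangent space of $\Eb_g(\ba)$ surjects onto the space of first-order deformations of the nodes. This is the second assertion.
\end{proof}

\begin{proposition}\label{propdim}
The stack $\Eb_g(\ba)$ is empty or of pure dimension $3g-3+n-D$.
\end{proposition}

\begin{proof}
By Proposition~\ref{propsmooth}, it suffices to compute the tangent space $T$ at a point where $C$ is smooth. The argument just given yields an exact sequence
$$0\to H^0(C,\cK)\to T\to H^1(C,\Omega^{-1})\xrightarrow{\ \mu\ }H^1(C,\cK)\to0,$$
so $\dim T=3g-3+n+\chi(\cK)$.

Let $\eta$ be a non-zero horizontal differential, with $\dv\eta=pZ+\sum a_iP_i$. Let $B=\ker(V:F_*\omega\to\omega)$ be the sheaf of locally exact differentials. Since $V$ is surjective, $\chi(B)=0$. As $V(\eta)=0$, there is a well-defined map
$$B\to\omega(-Z),\qquad df\mapsto V(f\eta).$$
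It is surjective: at a point with uniformizer $x$ where $\ord\eta\equiv a$ with $0\le a\le p-2$, the function $f=x^{p-1-a}$ gives a generator. Its kernel is $F_*\cK$ by Corollary~\ref{corlocal}(ii). Therefore
\[\chi(\cK)=-\chi(\omega(-Z))=\deg Z+1-g=-D.\qedhere\]
\end{proof}

For $a\in\{0,\dots,p-2\}$, write $a^*=p-2-a$.

\begin{proposition}\label{propglue}
The pull-backs of $\Eb_g(\ba)$ along the gluing maps
$$\Mb_{g-1,n+2}\to\Mb_{g,n},\qquad \Mb_{g_1,n_1+1}\times\Mb_{g_2,n_2+1}\to\Mb_{g,n}$$
are isomorphic, as stacks, to
$$\coprod_{a=0}^{p-2}\Eb_{g-1}(\ba,a,a^*),\qquad \coprod_{a=0}^{p-2}\Eb_{g_1}(\ba_1,a)\times\Eb_{g_2}(\ba_2,a^*).$$
Here $\ba_1$ and $\ba_2$ are the labels on the two sides.
\end{proposition}

\begin{proof}
Let $C/S$ be obtained from $\tilde C$ by identifying two sections $P'$ and $P''$. The sections of $\Omega_C$ are the sections of $\Omega_{\tilde C}$ with opposite residues at $P'$ and $P''$. Applying this to $w\theta$, we see that connections on $C$ correspond to connections on $\tilde C$ with opposite exponents $\rho,-\rho\in\cO_S(S)$ at these sections. One is exact if and only if the other is, as this can be checked on $C^\circ$.

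In the frame $dx/x$, the value of $h$ at $P'$ is $\rho^{p-1}-1$. So for an exact connection, $\rho$ is a locally constant function with values in $\F_p^\times$. If $\rho=a+1$, then $-\rho=a^*+1$.
\end{proof}

\section{Comparison with Witten's class}\label{sec4}

We use two results of Pandharipande, Pixton and Zvonkine, stated here for $r=p$. The first is \cite[Theorem 3]{PPZ15}, combined with the uniqueness in genus zero proved in \cite[\S1.2]{PPZ19}. Its proof uses the WDVV equations and Teleman's theorem, and is valid with complex coefficients.

\begin{theorem}\label{thmunique}
Let $\Lambda_{g,n}(\ba)\in H^{2D_g(\ba)}(\Mb_{g,n}(\C),\C)$ be classes indexed by $\ba\in\{0,\dots,p-2\}^n$, equal to zero when $D_g(\ba)\notin\Z$. Suppose that:
\begin{enumerate}[(i)]
\item they are compatible with permutations of the marked points;
\item the pull-backs of $\Lambda_{g,n}(\ba)$ along the gluing maps are
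$$\sum_a\Lambda_{g-1,n+2}(\ba,a,a^*)\quad\text{and}\quad\sum_a\Lambda_{g_1,n_1+1}(\ba_1,a)\otimes\Lambda_{g_2,n_2+1}(\ba_2,a^*);$$
\item $\Lambda_{g,n+1}(\ba,0)=\pi^*\Lambda_{g,n}(\ba)$, where $\pi$ forgets the last point;
\item $\Lambda_{0,3}(a_1,a_2,a_3)$ is $1$ if $a_1+a_2+a_3=p-2$ and $0$ otherwise, and
$$\Lambda_{0,4}(1,1,p-2,p-2)=\tfrac1p[\mathrm{pt}].$$
\end{enumerate}
Then $\Lambda_{g,n}(\ba)=W^p_{g,n}(\ba)$ for all $g$, $n$ and $\ba$.
\end{theorem}

The second is \cite[Theorem 2]{PPZ19}. Let $\rho_b$ be the irreducible representation of $\mathfrak{sl}_2(\C)$ of dimension $b+1$. If $\sum a_i=(n-2)p-2$, that is, if $D_0(\ba)=n-3$, then
\begin{equation}\label{eqsl2}
\int_{\Mb_{0,n}}W^p_{0,n}(\ba)=\frac{(n-3)!}{p^{n-3}}\dim\big(\rho_{a_1^*}\otimes\dots\otimes\rho_{a_n^*}\big)^{\mathfrak{sl}_2}.
\end{equation}

The stack $\Mb_{g,n}$ is smooth and proper over $\Z$, so specialization gives an isomorphism
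$$H^*(\Mb_{g,n,k},\Q_\ell)\cong H^*(\Mb_{g,n}(\C),\Q)\otimes\Q_\ell;$$
see \cite{BE}. We trivialize the Tate twists compatibly. The isomorphism commutes with pull-back along gluing, forgetful and permutation maps, since these are defined over $\Z$.

\begin{theorem}\label{thmmain}
If $D=D_g(\ba)$ is an integer, then $\varphi_*[\Eb_g(\ba)]=p^DW^p_{g,n}(\ba)$.
\end{theorem}

\begin{proof}
Put $\Lambda_{g,n}(\ba)=p^{-D}\varphi_*[\Eb_g(\ba)]$ when $D\in\Z$, and $\Lambda_{g,n}(\ba)=0$ otherwise. By Propositions~\ref{propfinite} and~\ref{propdim}, this is a class of degree $2D$. We fix an embedding of fields $\Q_\ell\hookrightarrow\C$ and verify the hypotheses of Theorem~\ref{thmunique}. Condition (i) is clear.

For (ii), formula \eqref{eqD} gives
$$D_g(\ba)=D_{g-1}(\ba,a,a^*)=D_{g_1}(\ba_1,a)+D_{g_2}(\ba_2,a^*).$$
So the fibre products in Proposition~\ref{propglue} are smooth of the expected dimension. The pull-back of $\varphi_*[\Eb_g(\ba)]$ is therefore the push-forward of the fundamental class of the fibre product. The same identities show that the powers of $p$ match.

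For (iii), the map $\pi$ is flat, so $\pi^*\varphi_*[\Eb_g(\ba)]$ is the push-forward of the fundamental class of the universal curve over $\Eb_g(\ba)$. Over $\M_{g,n+1}$, this universal curve is isomorphic to $\E_g(\ba,0)$, since exponent $1$ means that the connection is regular on $\omega$. By Proposition~\ref{propsmooth}, neither the universal curve nor $\Eb_g(\ba,0)$ has a component lying over the boundary. Hence the two cycles on $\Mb_{g,n+1}$ are equal. Also $D_g(\ba,0)=D_g(\ba)$.

For (iv), suppose first that $a_1+a_2+a_3=p-2$. The polynomial $x^{a_1}(x-1)^{a_2}$ has degree at most $p-2$, so it is a derivative. Thus $\Eb_0(\ba)=\Mb_{0,3}$, and $D=0$. For any other triple, $D$ is positive or non-integral, and $\Eb_0(\ba)$ is empty.

For $\ba=(1,1,p-2,p-2)$ we have $D=1$. So $\Eb_0(\ba)$ is a finite reduced subscheme of $\M_{0,4}$. With marked points $0,t,1,\infty$, the differential in question is
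$$x(x-t)(x-1)^{p-2}\,dx.$$
It is exact if and only if its coefficient of $x^{p-1}$, which is $2-t$, vanishes. Hence $\Eb_0(\ba)$ is one point and $\Lambda_{0,4}(\ba)=\frac1p[\mathrm{pt}]$.
\end{proof}

The following special case is the building block for both applications.

\begin{corollary}\label{corrigid}
Suppose that $\sum a_i=(n-2)p-2$. Then $\E_0(\ba)$ consists of
$$(n-3)!\,\dim\big(\rho_{a_1^*}\otimes\dots\otimes\rho_{a_n^*}\big)^{\mathfrak{sl}_2}$$
points. It is non-empty if and only if $a_i\ge n-3$ for every $i$.
\end{corollary}

\begin{proof}
The scheme $\Eb_0(\ba)$ is finite and reduced, and it equals $\E_0(\ba)$. So the count follows from Theorem~\ref{thmmain} and \eqref{eqsl2}. We have $\sum a_i^*=2(p+1-n)$. By the Clebsch-Gordan rule, there is a non-zero invariant if and only if no $a_i^*$ exceeds $p+1-n$.
\end{proof}

\section{Tango numbers}\label{sec5}

\begin{theorem}\label{thmtango}
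Let $g\ge2$.
\begin{enumerate}[(i)]
\item Every curve of genus $g$ has Tango number at least $\lfloor(g-1)/(p-1)\rfloor$, with equality for a general curve.
\item Let $(g-1)/(p-1)\le m\le(2g-2)/p$ and $n=2g-2-pm$. The set $\mathcal T_m\subset\M_g$ of curves with Tango number $m$ is non-empty of dimension $4g-4-(p-1)m$. The push-forward of $W^p_{g,n}(1,\dots,1)$ to $\Mb_g$ is the class of a non-zero effective $\Q$-cycle supported on the closure of $\mathcal T_m$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider a differential \eqref{eqdiv} with $\deg Z=m$ and all $a_i\ge1$. Then $D=g-1-m$, and the number of points is at most $\sum a_i=2g-2-pm$. By Proposition~\ref{propdim},
\begin{equation}\label{eqbound}
\dim\E_g(\ba)\le4g-4-(p-1)m,
\end{equation}
with equality when all $a_i$ are $1$ and the space is non-empty. Only finitely many $\ba$ occur for each $m$. So $\dim\mathcal T_m\le 4g-4-(p-1)m$, which is less than $3g-3$ if $m>(g-1)/(p-1)$.

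The differential \eqref{eqdiv} spans a line subbundle $\cO(Z)$ of $B$, and every line subbundle arises in this way. The bundle $B$ has rank $p-1$ and degree $(p-1)(g-1)$. By the theorem of Mukai and Sakai \cite{MS}, a bundle of rank $r$ and degree $\delta$ has a line subbundle of degree at least $(\delta-(r-1)g)/r$. For $B$ this gives degree at least $\lceil g/(p-1)\rceil-1=\lfloor(g-1)/(p-1)\rfloor$, which completes (i).

For (ii), it suffices to find a point of $\Eb_g(1^n)$ that is isolated in its fibre over $\Mb_g$. Indeed, some component then has an image of dimension $4g-4-(p-1)m$. For any such component, the general curve in the image is smooth and has Tango number at least $m$. By \eqref{eqbound} applied to larger values, its Tango number is exactly $m$. The assertion about the class then follows from Theorem~\ref{thmmain}.

We glue such a point from rational pieces of two kinds, both of which exist by Corollary~\ref{corrigid}:
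\begin{itemize}
\item $X(a)$, for $1\le a\le p-2$, has an input labelled $a$, an output labelled $p-1-a$, one socket labelled $p-2$, and one marked point labelled $1$;
\item $Y(a)$, for $0\le a\le p-2$, has an input and an output both labelled $a$, and $a+1$ sockets labelled $p-2$.
\end{itemize}
By Proposition~\ref{propglue}, the output of $X(a)$ can be glued to an input labelled $a-1$, and the output of $Y(a)$ to an input labelled $p-2-a$. To each socket we can glue a point of $\E_1(0)$, for instance a supersingular elliptic curve with its invariant differential.

Put $c=m(p-1)-(g-1)$. The hypotheses on $m$ say that $0\le c\le m(p-2)/2$. For $i\in\Z/m\Z$, set
$$y_i=\lfloor ic/m\rfloor-\lfloor(i-1)c/m\rfloor.$$
Then $\sum y_i=c$ and $y_i+y_{i+1}\le\lceil2c/m\rceil\le p-2$. Arrange $Y(y_1),\dots,Y(y_m)$ in a cycle. Between $Y(y_i)$ and $Y(y_{i+1})$, insert the possibly empty chain
$$X(p-2-y_i),\ X(p-3-y_i),\ \dots,\ X(y_{i+1}+1),$$
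and glue an elliptic curve to every socket. There are $m(p-2)-2c=n$ marked points and $n+c+m=g-1$ sockets. So we obtain a point of $\Eb_g(1^n)$.

The underlying curve $C$ remains stable without its marked points. Nearby points of the fibre over $[C]\in\Mb_g$ therefore arise by moving each marked point within its own component and varying the connection. By Proposition~\ref{propglue}, the labels at the nodes are locally constant. For these labels, each marked point has only finitely many possible positions, by Corollary~\ref{corrigid}. Since $\varphi$ is finite, our point is isolated.
\end{proof}

\section{Deformations of Artin-Schreier covers}\label{sec6}

A point of $\AS_g$ is a smooth curve $Y$ of genus $g$ with an automorphism $\sigma$ of order $p$ such that $Y/\sigma\cong\PP^1$. It has an equation $y^p-y=f(x)$ in which all poles of $f$ have order prime to $p$. The conductor at a branch point is the pole order plus one.

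Let $\be=(e_1,\dots,e_s)$, with $s\ge2$, be conductors whose sum $e$ is also a conductor. Put
$$a_i=p-\bar e_i,\qquad q_i=\lceil(e_i-1)/p\rceil,\qquad \ba(\be)=(a_1,\dots,a_s,\bar e-2).$$
Then $pq_i=e_i+a_i$ and $q_i\le e_i-1$. With the last marked point at $\infty$, the space $\E_0(\ba(\be))$ consists of the configurations for which
$$\frac{dx}{\prod(x-P_i)^{e_i}},\qquad\text{or equivalently}\qquad\prod(x-P_i)^{a_i}\,dx,$$
is exact.

\begin{lemma}\label{lemelem}
The space $\E_0(\ba(\be))$ is non-empty and finite if and only if \eqref{eqelem} holds.
\end{lemma}

\begin{proof}
The dimension in Proposition~\ref{propdim} is $(\sum\bar e_i-\bar e)/p-1$. It is zero if and only if $p+2\le\sum\bar e_i\le2p$, and then $\bar e=\sum\bar e_i-p$. In that case the condition of Corollary~\ref{corrigid} reads $p-\bar e_i\ge s-2$ and $\bar e-2\ge s-2$.
\end{proof}

\subsection{From exact forms to deformations and back}

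Let $R=k[[t]]$. We replace $R$ by a finite extension whenever necessary.

\begin{lemma}\label{lemconstruct}
Suppose that $\E_0(\ba(\be))\neq\emptyset$. Any cover with a branch point of conductor $e$ deforms over $R$ so that this point splits into $s$ points with conductors $e_1,\dots,e_s$, while the other conductors are unchanged.
\end{lemma}

\begin{proof}
Choose distinct $P_i\in k$ such that $\prod(x-P_i)^{a_i}$ has no monomial $x^j$ with $j\equiv-1\bmod p$. The same then holds for $\prod(x-tP_i)^{a_i}$. Let $G\in R[x]$ be its termwise integral, and put $\Phi=G/\prod(x-tP_i)^{pq_i}$. Then
$$d\Phi=\frac{dx}{\prod(x-tP_i)^{e_i}},\qquad\Phi\equiv\frac{x^{1-e}}{1-e}\bmod t.$$

Over an algebraic closure of $k((t))$, the polar part of $\Phi$ at $tP_i$ is $\Phi_1+\Phi_2^p$. Here $\Phi_1$ has pole order $e_i-1$, and $\Phi_2$ has pole order at most $q_i\le e_i-1$. For $\gamma\in k^\times$, the polar part of $\gamma\Phi$ is Artin-Schreier equivalent to $\gamma\Phi_1+\gamma^{1/p}\Phi_2$. We fix $\gamma$ such that this has pole order exactly $e_i-1$ for every $i$; only finitely many values are excluded.

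Let the given cover be $y^p-y=f(x)$, where $f$ has a pole of order $e-1$ at $x=0$, with polar part $f_0$. Since $p\nmid e-1$, there is a uniformizer $\zeta\in k[[x]]$ with $f=\gamma\zeta^{1-e}/(1-e)$. Let $x_i\in tR$ satisfy $\zeta(x_i)=tP_i$. By Weierstrass division,
$$\gamma\Phi(\zeta(x))\equiv\Psi\bmod R[[x]],\qquad\Psi=\frac{H(x)}{\prod(x-x_i)^{pq_i}},$$
where $H\in R[x]$ has smaller degree than the denominator. The reduction of $\Psi$ modulo $t$ is $f_0$.

The equation $y^p-y=f-f_0+\Psi$ thus reduces to the given one, and its geometric generic fibre has the required conductors. After enlarging $R$, the normalization of $\PP^1_R$ in this extension has a smooth generic fibre. Its genus is $g$, because $\sum e_i=e$. The special fibre is generically reduced, hence reduced by normality. It is birational to $Y$ and has arithmetic genus $g$, so it equals $Y$.
\end{proof}

For the converse we use the second step of the Galois filtration on the structure sheaf of the cover. The corresponding filtration on differentials is the one used by Booher and Cais \cite[\S3]{BC}.

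\begin{lemma}\label{lemdegen}
In a family of covers over $R$, suppose that a branch point of conductor $e$ is the specialization of exactly $s$ branch points, with conductors $e_1,\dots,e_s$. Then $e=\sum e_i$, and if $s\ge2$ then $\Eb_0(\ba(\be))\ne\emptyset$.
\end{lemma}

\begin{proof}
We may assume that the ramification points of the generic fibre are rational. The completed local rings at the given point are $A'=R[[z]]$ and $A=(A')^\sigma=R[[x]]$, where $x$ is the norm of $z$. Let $x_1,\dots,x_s\in tR$ be the branch points. The series $\sigma z-z$ has Weierstrass degree $e$, and its zeros have multiplicities $e_i$. So $e=\sum e_i$. From now on, let $s\ge2$.

We first record a local fact. A totally ramified $\Z/p\Z$-extension of a Laurent series field, of conductor $e'$, has a generator $y_0$ with $\sigma y_0=y_0+1$ such that $f_0=y_0^p-y_0$ has pole order $e'-1$. For $u_0$ and $u_1$ in the base field, $u_0$ and $u_1y_0$ have valuations that differ modulo $p$. So $u_0+u_1y_0$ is integral if and only if $u_0$ is integral and $\ord u_1\ge\lceil(e'-1)/p\rceil$. Now suppose that $\sigma y=y+1$ and that $by$ is integral, where $b$ lies in the base field and $\ord b=q$. Then $y=y_0+u$, where $u$ lies in the base field and has pole order at most $q$. Therefore
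\begin{equation}\label{eqlocal}
d(y^p-y)=df_0-du,\qquad\ord(df_0)=-e',\qquad\ord(du)\ge-q-1.
\end{equation}

Let $M=\ker((\sigma-1)^2:A'\to A')$. It is a reflexive module of rank $2$ over the two-dimensional regular local ring $A$, so it is free. Since $A$ is a direct summand of $A'$, the ideal $(\sigma-1)M\cong M/A$ of $A$ is principal. It is the unit ideal wherever $A'/A$ is \'etale, in particular at the prime $(t)$. By the local fact, it has valuation $q_i$ at $x_i$. So it is generated by $b=\prod(x-x_i)^{q_i}$.

Choose $v\in A'$ with $\sigma v=v+b$, and put $y=v/b$. Then $y^p-y=G/b^p$ with $G\in A$. We apply \eqref{eqlocal} at each $x_i$. As $q_i+1\le e_i$, it gives
$$\frac{G'\,dx}{b^p}=\frac{U\,dx}{\prod(x-x_i)^{e_i}}\qquad\text{with }U\in A.$$
We also apply \eqref{eqlocal} on the special fibre, where $q=\sum q_i\le e-2$. It shows that the reduction of this differential has pole order exactly $e$. Hence $U$ is a unit, and
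$$G'=U\prod(x-x_i)^{a_i}.$$

Consider the stable model of $(\PP^1;x_1,\dots,x_s,\infty)$ over $R$, with its unique connection $\nabla$ of type $\ba(\be)$. The form $\eta=\prod(x-x_i)^{a_i}dx$ is horizontal. Each component of the special fibre has a coordinate $X$ with $x=x_j+\tau X$, for some $j$ and some non-zero $\tau\in tR$. After this substitution, $U$ reduces to a non-zero constant, and $G'$ has no monomial $X^l$ with $l\equiv-1\bmod p$. Dividing by a suitable power of $t$ and reducing, we find that the reduction of $\eta$ on this component is a non-zero exact differential. By Lemma~\ref{lemh}, $h(\nabla)$ vanishes on every component. So the special fibre is a point of $\Eb_0(\ba(\be))$.
\end{proof}

\subsection{Closure relations and connectedness}

\begin{theorem}\label{thmAS}
For partitions $E$ and $E'$ of $d+2$ into conductors, the following are equivalent:
\begin{enumerate}[(i)]
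\item $\Gamma_E$ is contained in the closure of $\Gamma_{E'}$;
\item $\Gamma_E$ meets the closure of $\Gamma_{E'}$;
\item $E'$ is obtained from $E$ by a (possibly empty) sequence of elementary splittings.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemmas~\ref{lemelem} and~\ref{lemconstruct} show that (iii) implies (i), and (i) clearly implies (ii).

Assume (ii). There is a family over $R$ with special fibre in $\Gamma_E$ and generic fibre in $\Gamma_{E'}$. By Lemma~\ref{lemdegen}, it suffices to prove the following: if $\Eb_0(\ba(\be))\neq\emptyset$, then $\be$ is obtained from $e$ by elementary splittings.

Choose a point of $\Eb_0(\ba(\be))$ with as many nodes as possible, and root its dual tree at $\infty$. Each node separates a set $I$ of marked points from the root. By Propositions~\ref{propfinite} and~\ref{propglue}, its label on the side of the root is congruent to $-e_I$, where $e_I=\sum_{i\in I}e_i$. No label is $-1$ modulo $p$, so $e_I$ is a conductor. Each component therefore defines a splitting of a conductor into a tuple $\be'$, together with a point of $\E_0(\ba(\be'))$.

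Suppose that one of these spaces has positive dimension. Since $\Eb_0(\ba(\be'))$ is projective and the moduli spaces of smooth pointed rational curves are affine, it contains a singular curve. Gluing this curve in place of the component would increase the number of nodes. So all these spaces are finite, and by Lemma~\ref{lemelem} all the splittings are elementary.
\end{proof}

\begin{corollary}\label{corconn}
Let $p\ge5$ and $d\geq1$. The space $\AS_g$ is connected if and only if $d=1$ or $d\ge2p-3$.
\end{corollary}

\begin{proof}
Put $N=d+2$, and let $\sim$ be the equivalence relation generated by elementary splittings. The strata are irreducible and finite in number. So by Theorem~\ref{thmAS}, the connected components correspond to the equivalence classes of partitions of $N$. For $N=3$ there is only one partition.

Let $4\le N\le2p-2$. Consider $(2,\dots,2)$ or $(3,2,\dots,2)$, according to the parity of $N$. None of its parts can be split. Nor can it result from a splitting, since that requires $\sum(e_i-1)\ge p$ for some of its parts, whereas the sum over all parts is $\lceil N/2\rceil<p$. It is not the only partition of $N$, so $\AS_g$ is disconnected.

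Now let $N\ge2p-1$. The case $s=2$ of \eqref{eqelem} gives
$$(e)\sim(p,e-p)\ \text{ if }e\ge p+2,\qquad (u,v)\sim(u+v)\ \text{ if }u,v\le p\text{ and }u+v\ge p+2.$$
So each class contains a partition $e_1\ge e_2\ge\cdots$ with all parts at most $p$.

We can also arrange that one part equals $p$. Suppose that $e_1<p$. The sum of all the $e_i-1$ is at least $N/2>p-1$, so there is a least $s$ with $\sum_{i\le s}(e_i-1)\ge p$. Then $s\geq 2$ and $\sum_{i<s}(e_i-1)\le p-1$. This gives $e_1\le p+2-s$. It also gives $(s-1)(e_s-1)\le p-1$, and hence $(s-1)+(e_s-1)\le p$. Therefore
$$p+s\le e_1+\dots+e_s\le(p-1)+(s-1)+e_s\le2p.$$
So these $s$ parts can be merged into one, from which we split off a part $p$.

In a given class, consider the partitions that contain $p$ and have all parts at most $p$. Choose one with as few parts less than $p$ as possible, and suppose that $u$ and $v$ are two such parts. If $u+v\ge p+2$, then $(u,v)\sim(p,u+v-p)$. If $u+v\le p$, then using \eqref{eqelem} with $s=3$ in the middle step,
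$$(p,u,v)\sim(p-1,u+1,v)\sim(p+u+v)\sim(p,u+v).$$
Both cases contradict minimality, so $u+v=p+1$. Then
$$(p,u,v)\sim(p-1,u+1,v)\sim(p-1,p,2),$$
and we may assume that $\{u,v\}=\{2,p-1\}$. A third part $w<p$ would satisfy $w+2=w+p-1=p+1$, which is impossible for $p\geq5$.

Thus the partition consists of copies of $p$ together with nothing else, or a single smaller part, or the pair $(2,p-1)$. Such a partition is determined by $N$, so there is only one class.
\end{proof}

\section{Examples}\label{sec7}

In the first two examples, both sides of Theorem~\ref{thmmain} can be seen directly.

\begin{example}
Let $g=1$ and $\ba=(0)$. In the frame of an invariant differential, $w$ is a constant and $c$ is the Hasse invariant. The equation $h=0$ becomes $w^{p-1}=c$, which defines the Igusa curve. Its degree $p-1$ over $\Mb_{1,1}$ agrees with the known value $W^r_{1,1}(0)=r-1$.
\end{example}

\begin{example}
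Let $g=0$, $n=p+1$ and $a_i=p-2$ for all $i$. By Corollary~\ref{corrigid}, $\E_0(\ba)$ has $(p-2)!$ points. The differential $dx/(x^p-x)^2$ is exact, and the orderings of $\PP^1(\F_p)$ give $(p+1)!/\#\mathrm{PGL}_2(\F_p)=(p-2)!$ configurations. So there are no others.
\end{example}

\begin{example}
Let $p=3$ and $g=4$. By Theorem~\ref{thmtango}, a general curve has Tango number $1$, and the curves with Tango number $2$ form a divisor. The formula for $3$-spin classes in \cite{PPZ15} gives $W^3_{4,0}=\frac23(10\lambda-\delta_0-2\delta_1)$. Hence
$$\varphi_*[\Eb_4]=20\lambda-2\delta_0-4\delta_1.$$
The absence of $\delta_2$ matches Proposition~\ref{propglue}: a node separating two curves of genus $2$ would need the label $2=p-1$, which is not allowed.
\end{example}

\begin{example}
For $p=5$ and $d=7$, the elementary splittings of $9$ are $(5,4)$, $(4,3,2)$, $(3,3,3)$ and $(3,2,2,2)$. Those of $7$ are $(5,2)$ and $(4,3)$. This reproduces the graph computed in \cite[\S2.3]{DangHT}.

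The first case left open there is $p=7$ and $g=33$, where $d+2=13$. For smaller $d\ge2$, the partition with the most parts is isolated. Here $(3,2,2,2,2,2)$ is an elementary splitting of $13$, and $\AS_{33}$ is connected.
\end{example}

\begin{thebibliography}{99}

\bibitem{BE} T.~van den Bogaart and B.~Edixhoven, \emph{Algebraic stacks whose number of points over finite fields is a polynomial}, in: Number fields and function fields---two parallel worlds, Progr. Math. 239, Birkh\"auser, 2005.

\bibitem{BC} J.~Booher and B.~Cais, \emph{$a$-numbers of curves in Artin-Schreier covers}, Algebra Number Theory 14 (2020).

\bibitem{BRZ} A.~Buryak, P.~Rossi and D.~Zvonkine, \emph{Moduli spaces of residueless meromorphic differentials and the KP hierarchy}, Geom. Topol. 28 (2024).

\bibitem{Chiodo} A.~Chiodo, \emph{The Witten top Chern class via $K$-theory}, J. Algebraic Geom. 15 (2006).

\bibitem{DangConn} H.~Dang, \emph{Connectedness of the moduli space of Artin-Schreier curves of fixed genus}, J. Algebra 547 (2020).

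\bibitem{DangHT} H.~Dang, \emph{Hurwitz trees and deformations of Artin-Schreier covers}, arXiv:2002.03719.

\bibitem{FSZ} C.~Faber, S.~Shadrin and D.~Zvonkine, \emph{Tautological relations and the $r$-spin Witten conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem{FJR} H.~Fan, T.~Jarvis and Y.~Ruan, \emph{The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. 178 (2013).

\bibitem{Hippold} M.~Hippold, \emph{The moduli space of twisted exact differential forms on curves in positive characteristic}, arXiv:2606.19241.

\bibitem{Hoshi} Y.~Hoshi, \emph{A note on the existence of Tango curves}, Kodai Math. J. 44 (2021).

\bibitem{MS} S.~Mukai and F.~Sakai, \emph{Maximal subbundles of vector bundles on a curve}, Manuscripta Math. 52 (1985).

\bibitem{PPZ15} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on $\Mb_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

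\bibitem{PPZ19} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Tautological relations via $r$-spin structures}, with an appendix written with F.~Janda, J. Algebraic Geom. 28 (2019).

\bibitem{PV} A.~Polishchuk and A.~Vaintrob, \emph{Algebraic construction of Witten's top Chern class}, Contemp. Math. 276 (2001).

\bibitem{PZ} R.~Pries and H.~J.~Zhu, \emph{The $p$-rank stratification of Artin-Schreier curves}, Ann. Inst. Fourier 62 (2012).

\bibitem{Raynaud} M.~Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in: C.~P.~Ramanujam---a tribute, Springer, 1978.

\bibitem{Tango} H.~Tango, \emph{On the behavior of extensions of vector bundles under the Frobenius map}, Nagoya Math. J. 48 (1972).

\bibitem{Teleman} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem{Wak} Y.~Wakabayashi, \emph{Moduli of Tango structures and dormant Miura opers}, Mosc. Math. J. 20 (2020).

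\bibitem{Witten} E.~Witten, \emph{Algebraic geometry associated with matrix models of two-dimensional gravity}, in: Topological methods in modern mathematics, Publish or Perish, 1993.

\end{thebibliography}

\end{document}
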